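\documentclass[12pt]{amsart}

\usepackage{amssymb,amsthm,esint}

\newcommand{\dvol}{\operatorname{dvol}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{Upper Ricci bounds for limits of Riemannian metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

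\begin{abstract}
By work of Lohkamp, an upper bound on Ricci curvature can be lost in a
uniform limit of metrics. We show that it is kept in a $C^\alpha$-limit,
for every $\alpha > 0$. More generally, for uniformly elliptic sequences in
$W^{s,p}$, the bound is kept if $sp > 2$, while if $sp < 2$ then every
metric is a limit of metrics with arbitrarily negative Ricci curvature.
We give applications to Ricci measures and to isometry groups.
\end{abstract}

\maketitle

\section{Introduction} \label{sect1}

Lower curvature bounds are known to survive very weak limits. A lower
bound on Ricci curvature is preserved by measured Gromov-Hausdorff
convergence \cite{LV,Sturm}, and a lower bound on scalar curvature is
preserved by uniform convergence of the metric tensor \cite{Bamler,Gromov}.
Upper Ricci bounds are different. Lohkamp proved that on a closed manifold
of dimension at least three, for any $K \in \R$, the metrics with
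$\Ric(g) < Kg$ are $C^0$-dense in the space of all metrics
\cite{Lohkamp94,Lohkamp95}. This paper concerns the question of how
regular such an approximation can be.

It cannot be made in $C^1$. If $X$ and $Y$ are vector fields, one of
which has compact support, then
\begin{equation} \label{1.1}
\int_M \Ric(X,Y) \, \dvol = \int_M \big[ (\dive X)(\dive Y) -
\tr (\nabla X \circ \nabla Y) \big] \dvol .
\end{equation}
The right-hand side contains only first derivatives of the metric, so an
upper Ricci bound passes to $C^1$-limits. Lott \cite{Lott} took the
right-hand side, as a quadratic form on Lipschitz vector-valued
half-densities, to be the definition of the Ricci curvature of a singular
metric.

This leaves the range between $C^0$ and $C^1$, for which we know of no
earlier result. Related problems suggest that Lohkamp's flexibility should
persist in some H\"older class. The Nash-Kuiper embedding theorem extends
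from $C^1$ to $C^{1,\alpha}$ for small $\alpha$ \cite{CDS}. Wan \cite{Wan}
recently showed that an upper bound on scalar curvature can be lost along a
uniformly convergent sequence with bounded Lipschitz norms, and so in a
$C^\alpha$-limit for every $\alpha < 1$.

We show that for Ricci curvature, no positive H\"older exponent is
possible. We also find the threshold in the Sobolev scale. Let $M$ be a
closed manifold of dimension $n \ge 3$ with a background metric
$\widehat g$. Call a sequence of metrics $\{g_i\}$ {\em uniformly elliptic}
if $\Lambda^{-1} \widehat g \le g_i \le \Lambda \widehat g$ for some
$\Lambda$ independent of $i$.

\begin{theorem} \label{main}
Let $g$ be a smooth metric on $M$. Let $K \in \R$, $s \in (0,1]$ and
$p \in [1, \infty]$.
\begin{enumerate}
\item[(a)] Suppose that $sp > 2$. Let $\{g_i\}$ be a uniformly elliptic
sequence of smooth metrics that is bounded in $W^{s,p}$ and converges to
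$g$ in measure. If $\Ric(g_i) \le K g_i$ for all $i$ then $\Ric(g) \le Kg$.
\item[(b)] Suppose that $sp < 2$. Then there is a uniformly elliptic
sequence of smooth metrics with $\Ric(g_i) < K g_i$ that converges to $g$
in $W^{s,p}$.
\end{enumerate}
In particular, for every $\alpha > 0$, the condition $\Ric(g) \le Kg$ is
closed in the $C^\alpha$-topology on smooth metrics.
\end{theorem}

The borderline case $sp = 2$ is not settled here; see Remark \ref{border}.

In part (a), the hypotheses give no direct control on the Christoffel
symbols when $s < 1$. Hence one cannot pass to the limit in (\ref{1.1}) with
fixed $X$ and $Y$. We instead apply (\ref{1.1}) to test objects that,
like Lott's, can be nonsmooth, but we let the test objects depend
on the metric. They are gradients of harmonic functions, multiplied by a
nonnegative matrix that decreases as the Gram matrix of the gradients
increases. With this choice, the upper Ricci bound itself gives an
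$L^2$-bound on the connection, wherever the Gram matrix is nearly constant.
When $sp > 2$, the remaining set has small capacity and can be cut out. When
$sp < 2$ there is room to push all of the unwanted curvature into such a
set, which is how part (b) is proved.

For H\"older metrics we can say more, and the limit need not be smooth.
Given $\alpha \in (0,1)$, let $\cM(\alpha, \Lambda, K)$ be the set of smooth
metrics $g$ on $M$ with $g \ge \Lambda^{-1} \widehat g$,
$\| g \|_{C^\alpha} \le \Lambda$ and $\Ric(g) \le Kg$.

\begin{theorem} \label{holder}
\begin{enumerate}
\item[(a)] The integral $\int_M |\Ric(g)| \, \dvol_g$ is bounded on
$\cM(\alpha, \Lambda, K)$.
\item[(b)] Suppose that $g_i \in \cM(\alpha, \Lambda, K)$ converge uniformly
to $g$. Then every point has harmonic coordinates in which $g$ is
$W^{1,2}$-regular and has a Ricci measure ${\mathcal R} \le Kg$. The
tensors $\Ric(g_i)$ converge to ${\mathcal R}$ in the weak-$*$ topology.
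\item[(c)] If $K < 0$ then the order of the isometry group is bounded on
$\cM(\alpha, \Lambda, K)$.
\end{enumerate}
\end{theorem}

Several earlier results are related to these. Dai, Shen and Wei \cite{DSW}
bounded the order of the isometry group when the Ricci curvature lies
between two negative constants, the injectivity radius is bounded below and
the volume is bounded above. By the compactness theorem of Anderson and
Cheeger \cite{AC}, such manifolds lie in finitely many classes
$\cM(\alpha, \Lambda, K)$, up to diffeomorphism. Theorem \ref{holder}(c)
thus extends their result, with no lower bound on curvature. Distributional
curvature for $W^{1,2}$-metrics was considered by Geroch and Traschen
\cite{GT}. Mondino and Ryborz \cite{MR} related distributional lower Ricci
bounds to synthetic ones.

As for methods, the use of harmonic functions in this subject goes back to
\cite{AC,CC,DK}. Our test matrix is a one-sided version of a classical device
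for elliptic systems with quadratic growth and small oscillation \cite{HW}.
The proof of Theorem \ref{main}(b) uses Lohkamp's local model, and his way of
spreading its negative curvature by conformal deformations
\cite{Lohkamp94}. The new step there is the concentration of curvature in
codimension two.

Section \ref{sect2} collects notation and quoted results. Section
\ref{sect3} contains the proof of Theorem \ref{main}(a), and Section
\ref{sect4} that of Theorem \ref{holder}. The metrics of Theorem
\ref{main}(b) are constructed in Section \ref{sect5}.

\section{Background} \label{sect2}

We sum over repeated indices. The Euclidean metric is denoted by $\delta$.
The size of a symmetric matrix is its operator norm. The letter $C$ denotes
a constant that can change from line to line.

Function spaces on $M$ are defined using a finite atlas. For $s \in (0,1)$
and $p < \infty$, the $W^{s,p}$-norm on a Euclidean domain $U$ is
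$\|f\|_{L^p} + [f]_{s,p}$, where
\begin{equation} \label{2.1}
[f]_{s,p}^p = \int_U \int_U \frac{|f(y) - f(z)|^p}{|y-z|^{n+sp}} \, dy \, dz .
\end{equation}
The space $W^{1,p}$ is the usual one, and $W^{s,\infty} = C^{0,s}$. Suppose
that $p < \infty$, and that a smooth tensor field $f$ on $M$ has $|f| \le a$,
$|\nabla f| \le a/\sigma$ and $\vol(\supp f) \le v$, with $\sigma \le 1$. The
interpolation inequality
$\|f\|_{W^{s,p}} \le C \|f\|_{L^p}^{1-s} \|f\|_{W^{1,p}}^s$ gives
\begin{equation} \label{2.2}
\|f\|_{W^{s,p}} \le C a \, \sigma^{-s} v^{1/p}.
\end{equation}

Let ${\mathcal D}$ be the density bundle. For compactly supported Lipschitz
sections $V$ and $W$ of $TM \otimes {\mathcal D}^{1/2}$, Lott's form is
\begin{equation} \label{2.3}
Q(V,W) = \int_M \left[ (\nabla_i V^i)(\nabla_j W^j) -
(\nabla_i V^j)(\nabla_j W^i) \right].
\end{equation}
If $g$ is smooth, $V = X \otimes \sqrt{\dvol}$ and
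$W = Y \otimes \sqrt{\dvol}$ then this is (\ref{1.1}). In coordinates, $Q$ is
a sum of integrals of the types $\int \Gamma \, v \, \partial w$,
$\int \Gamma \, w \, \partial v$ and $\int \Gamma \Gamma \, v w$, where
$\Gamma$ stands for the Christoffel symbols and $v, w$ for the components of
$V, W$ \cite[Section 3.1]{Lott}. Hence $Q(V,W)$ is defined for
$\Gamma \in L^2_{loc}$, and is continuous with respect to
$L^2_{loc}$-convergence of $\Gamma$. Suppose that
$Q(V,W) = \int \langle V, {\mathcal R} W \rangle$, for a continuous linear
functional ${\mathcal R}$ on the compactly supported continuous sections of
$S^2(TM) \otimes {\mathcal D}$. Then ${\mathcal R}$ is called the
{\em Ricci measure}.

Let $g$ be smooth and let $h$ be a symmetric $2$-tensor field with
$|h| \le \frac12$. Expressing $\Ric(g+h) - \Ric(g)$ in terms of the difference
of the two connections gives
\begin{equation} \label{2.4}
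\Ric(g+h) = \Ric(g) + \cL_g h + O \big( |h| \, |\nabla^2 h| +
|\nabla h|^2 \big),
\end{equation}
where the implied constant depends only on $n$ and
\begin{equation} \label{2.5}
2 (\cL_g h)_{ab} = \nabla^c \nabla_a h_{bc} + \nabla^c \nabla_b h_{ac} -
\Delta h_{ab} - \nabla_a \nabla_b \tr h .
\end{equation}

The only result of Lohkamp that enters our proofs is the following one.

\begin{proposition}[\cite{Lohkamp94}] \label{island}
If $n \ge 3$ then there is a smooth metric $\delta + b^*$ on $\R^n$ which has
negative Ricci curvature in the open unit ball, with $b^* = 0$ outside of
that ball.
\end{proposition}

In coordinates, a function $v$ is $g$-harmonic if $\dive(A \nabla v) = 0$,
where $A = \sqrt{\det g} \, g^{-1}$. We use the $C^{1,\alpha}$-Schauder
estimates for such equations \cite[Section 8.11]{GilT}. We also use Meyers'
estimate \cite{Meyers}. It says that if $A$ is measurable and symmetric with
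$\Lambda^{-1} I \le A \le \Lambda I$, then there are $q > 2$ and $C$,
depending only on $n$ and $\Lambda$, so that any weak solution in a ball
$B_t$ satisfies
\begin{equation} \label{2.7}
\Big( \fint_{B_{t/2}} |\nabla v|^q \Big)^{1/q} \le
C \Big( \fint_{B_t} |\nabla v|^2 \Big)^{1/2}.
\end{equation}

\section{Limits of upper Ricci bounds} \label{sect3}

This section proves Theorem \ref{main}(a). Subsection \ref{subsect3.1}
derives a Hessian estimate for harmonic functions from an upper Ricci bound.
Subsection \ref{subsect3.2} shows that its hypothesis holds outside of a set
of small capacity. The limit is taken in Subsection \ref{subsect3.3}.

\subsection{A Hessian estimate} \label{subsect3.1}

Let $g$ be a smooth metric on an $n$-manifold $U$. Let
$u = (u^1, \ldots, u^n)$ consist of harmonic functions. Put
$G^{ab} = \langle \nabla u^a, \nabla u^b \rangle$. In this subsection, all
integrals are with respect to $\dvol_g$.

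\begin{lemma} \label{identity}
If $\Phi \in C^0 \cap W^{1,2}$ is a compactly supported function on $U$ with
values in symmetric matrices then
\begin{equation} \label{3.2}
\int \Phi_{ab} \Big( \Ric(\nabla u^a, \nabla u^b) +
\langle \Hess u^a, \Hess u^b \rangle \Big) =
- \frac12 \int \langle \nabla \Phi_{ab}, \nabla G^{ab} \rangle .
\end{equation}
\end{lemma}
\begin{proof}
By approximation, we can assume that $\Phi$ is smooth. For each $a$ and $b$,
apply (\ref{1.1}) to $X = \Phi_{ab} \nabla u^a$ and $Y = \nabla u^b$. As
$\dive Y = 0$, the integrand on the right-hand side is
\[
- (\Hess u^b)(\nabla \Phi_{ab}, \nabla u^a) -
\Phi_{ab} \langle \Hess u^a, \Hess u^b \rangle .
\]
Now sum over $a$ and $b$, using the symmetry of $\Phi$ and
\begin{equation} \label{3.3}
dG^{ab} = (\Hess u^a)(\nabla u^b, \cdot) + (\Hess u^b)(\nabla u^a, \cdot).
\qedhere
\end{equation}
\end{proof}

Solving (\ref{3.3}) for the Hessians gives
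\[
2 (\Hess u^a)(\nabla u^b, \nabla u^c) =
dG^{ab}(\nabla u^c) + dG^{ac}(\nabla u^b) - dG^{bc}(\nabla u^a).
\]
At a point where $|G - I| \le \frac12$, the gradients form a basis with Gram
matrix $G$. Hence at such a point,
\begin{equation} \label{3.4}
C(n)^{-1} |\nabla G|^2 \le |\Hess u|^2 \le C(n) |\nabla G|^2 ,
\end{equation}
where $|\nabla G|^2 = \sum_{a,b} |\nabla G^{ab}|^2$ and
$|\Hess u|^2 = \sum_a |\Hess u^a|^2$.

\begin{proposition} \label{hessian}
There are $\eps_0 > 0$ and $C$, depending only on $n$, with the following
property. Suppose that $\Ric(g) \le Kg$. Let $\chi$ be a compactly supported
Lipschitz function. Suppose that $|G - I| \le \eps \le \eps_0$ wherever
$\chi \neq 0$. Then
\begin{equation} \label{3.6}
\int \chi^2 \big( |\nabla G|^2 + |\Hess u|^2 \big) \le
C \int \big( \eps^2 |\nabla \chi|^2 + \eps |K| \chi^2 \big).
\end{equation}
\end{proposition}
\begin{proof}
Put $N = (1+\eps) I - G$, so that $0 \le N \le 2 \eps I$ wherever
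$\chi \neq 0$. Taking $\Phi = \chi^2 N$ in (\ref{3.2}) gives
\begin{align*}
\frac12 \int \chi^2 |\nabla G|^2 = {} & \int \chi^2 N_{ab}
\Big( \Ric(\nabla u^a, \nabla u^b) +
\langle \Hess u^a, \Hess u^b \rangle \Big) \\
& + \int \chi N_{ab} \langle \nabla \chi, \nabla G^{ab} \rangle .
\end{align*}
Since $N$ is nonnegative,
$N_{ab} \Ric(\nabla u^a, \nabla u^b) \le K N_{ab} G^{ab} \le C \eps |K|$.
From (\ref{3.4}), the Hessian term is at most
$C \eps \int \chi^2 |\nabla G|^2$. The last term is at most
$\frac18 \int \chi^2 |\nabla G|^2 + C \eps^2 \int |\nabla \chi|^2$. If
$\eps_0$ is small then the terms with $|\nabla G|^2$ can be absorbed into the
left-hand side. Using (\ref{3.4}) again, we obtain (\ref{3.6}).
\end{proof}

\subsection{Gradients of harmonic functions} \label{subsect3.2}

We need a Schauder estimate at a single point. The argument is the standard
Campanato iteration; compare \cite{DongKim}.

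\begin{lemma} \label{campanato}
Let $A$ be a continuous symmetric matrix function on $B_1 \subset \R^n$ with
$\Lambda^{-1} I \le A \le \Lambda I$. Suppose that
$\fint_{B_t} |A - A(0)| \le N t^\gamma$ for all $t \le 1$, where
$\gamma \in (0,1)$. Let $v \in C^1 \cap W^{1,2}$ be a weak solution of
$\dive(A \nabla v) = 0$. Then for $t \le 1$,
\[
\Big| \nabla v(0) - \fint_{B_t} \nabla v \Big| \le
C t^\beta \| \nabla v \|_{L^2(B_1)},
\]
where $\beta > 0$ and $C$ depend only on $n$, $\Lambda$, $N$ and $\gamma$.
\end{lemma}
\begin{proof}
Write $m(t) = \fint_{B_t} \nabla v$ and
\[
E(t)^2 = \fint_{B_t} |\nabla v - m(t)|^2, \qquad
D(t)^2 = \fint_{B_t} |\nabla v|^2 .
\]
Let $w$ solve $\dive(A(0) \nabla w) = 0$ in $B_{t/2}$, with the boundary
values of $v$. By the energy estimate, H\"older's inequality, (\ref{2.7})
and the boundedness of $A$,
\[
\fint_{B_{t/2}} |\nabla (v-w)|^2 \le
C \fint_{B_{t/2}} |A - A(0)|^2 |\nabla v|^2 \le C t^{2\beta} D(t)^2,
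\]
where $\beta = \gamma (q-2)/(2q) < \frac12$. The interior estimates for $w$
then give, for $\tau \in (0, \frac14)$,
\[
E(\tau t) \le C_0 \tau E(t) + C_\tau t^\beta D(t),
\]
with $C_0$ independent of $\tau$. Fix $\tau$ so that
$C_0 \tau \le \frac12 \tau^\beta$, and use the subscript $k$ for values at
$t = \tau^k$. We have
\[
|m_{k+1} - m_k| \le \tau^{-n/2} E_k, \qquad D_k \le |m_k| + E_k .
\]
Hence $F_k = |m_k| + 2 \tau^{-n/2} E_k$ satisfies
$F_{k+1} \le (1 + C \tau^{k\beta}) F_k$. It follows that $D_k \le C D_0$ for
all $k$. Then $E_{k+1} \le \frac12 \tau^\beta E_k + C \tau^{k \beta} D_0$, so
$E_k \le C \tau^{k\beta} D_0$. As $m_k \rightarrow \nabla v(0)$, summation
proves the lemma for $t = \tau^k$. For $\tau^{k+1} < t < \tau^k$, we use
$|m(t) - m_k| \le \tau^{-n/2} E_k$.
\end{proof}

Let $g_i$ and $g$ be as in Theorem \ref{main}(a). By the inclusions between
the spaces $W^{s,p}$, we can assume that $s < 1$ and $p < \infty$, keeping
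$sp > 2$. Let $B_r$ be a Euclidean ball whose closure lies in a coordinate
chart. Let $u_i$ and $u$ be the $\R^n$-valued functions on $B_r$ that are
harmonic for $g_i$ and $g$, respectively, and equal the coordinate function
$x$ on $\partial B_r$. Let $A_i$ and $A$ be the coefficient matrices of the
two equations. Componentwise,
\[
\int A_i \nabla (u_i - u) \cdot \nabla (u_i - u) =
\int (A - A_i) \nabla u \cdot \nabla (u_i - u).
\]
As $A_i \rightarrow A$ boundedly in measure, $u_i \rightarrow u$ in
$W^{1,2}(B_r)$.

\begin{proposition} \label{cutoff}
There are Lipschitz functions $\eta_i : B_r \rightarrow [0,1]$ so that
$\eta_i \rightarrow 1$ in $W^{1,2}(B_r)$ and
\[
\lim_{i \rightarrow \infty} \; \sup_{B_{r/2} \cap \{ \eta_i > 0 \}}
\big( |g_i - g| + |du_i - du| \big) = 0 .
\]
\end{proposition}
\begin{proof}
The constants in this proof can depend on $r$, but not on $i$. Put
$f_i = g_i - g$. Choose $\gamma > 0$ so that $\kappa = (s - \gamma) p - 2$ is
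positive. Given $x \in B_{r/2}$ and $t \le r/4$, call the ball $B = B_t(x)$
{\em bad} if
\begin{equation} \label{3.9}
\fint_B \fint_B |f_i(y) - f_i(z)| \, dy \, dz > t^\gamma .
\end{equation}
A bad ball has $t^{n + \gamma} \le C \| f_i \|_{L^1}$. Hence its radius is at
most $t_i$, where $t_i \rightarrow 0$. By Jensen's inequality, a bad ball
also satisfies
\begin{equation} \label{3.10}
t^{n-2} = t^\kappa \, t^{n - (s-\gamma)p} \le C t_i^\kappa \int_B \int_B
\frac{|f_i(y) - f_i(z)|^p}{|y-z|^{n+sp}} \, dy \, dz .
\end{equation}

Fix $i$. Since $f_i$ is smooth and $\gamma < 1$, the radii of the bad balls
have a positive lower bound. By Vitali's lemma, there are finitely many
disjoint bad balls $B_{\sigma_j}(x_j)$ so that the balls
$B_{5 \sigma_j}(x_j)$ cover all of the bad balls. From (\ref{3.10}),
\[
\sum_j \sigma_j^{n-2} \le C t_i^\kappa [f_i]_{s,p}^p \le C t_i^\kappa .
\]
For each $j$, take a $\sigma_j^{-1}$-Lipschitz function with values in
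$[0,1]$ that vanishes on $B_{5\sigma_j}(x_j)$ and is one outside of
$B_{6\sigma_j}(x_j)$. Let $\eta_i$ be the minimum of these functions, or one
if there are no bad balls. Then
$\| \eta_i - 1 \|_{W^{1,2}}^2 \le C \sum_j \sigma_j^{n-2}$, which tends to
zero as $i \rightarrow \infty$.

Suppose that $x \in B_{r/2}$ and $\eta_i(x) > 0$. No ball centered at $x$ is
bad. The averages of $f_i$ over $B_t(x)$ and $B_{t/2}(x)$ therefore differ by
at most $C t^\gamma$. Summing over dyadic radii gives
\begin{equation} \label{3.11}
\fint_{B_t(x)} |f_i - f_i(x)| \le C t^\gamma \qquad \text{for } t \le r/4 .
\end{equation}
As $g$ is smooth and the metrics are uniformly elliptic, the same estimate
holds for $A_i$. Applying Lemma \ref{campanato} on $B_{r/4}(x)$, along with
(\ref{3.11}) and the smoothness of $u$, we find
\[
|f_i(x)| + |du_i(x) - du(x)| \le C t^\beta +
C t^{-n} \int_{B_r} \big( |f_i| + |du_i - du| \big)
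\]
for all $t \le r/4$. The right-hand side is independent of $x$. Let
$i \rightarrow \infty$ and then $t \rightarrow 0$.
\end{proof}

\subsection{Passing to the limit} \label{subsect3.3}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Take $m \in M$ and a $g$-unit vector $e \in T_mM$. Choose normal coordinates
for $g$ at $m$ with $\partial_1 = e$ at $m$. For small $r$, let $u_i$, $u$
and $\eta_i$ be as above, on the ball $B_r$ centered at $m$. Let $G_i$ and
$G$ be the Gram matrices of $(g_i, u_i)$ and $(g, u)$. In this proof, $C$ is
independent of both $i$ and $r$.

After rescaling $B_r$ to the unit ball, $g$ differs from $\delta$ by
$O(r^2)$ in each $C^k$-norm. The Schauder estimates give
$|du - I| \le C r^2$, and so $|G - I| \le C r^2$. By Proposition
\ref{cutoff}, for large $i$ we have $|G_i - I| \le C r^2$ on
$B_{r/2} \cap \{\eta_i > 0\}$.

Take $\chi \in C^\infty_c(B_{r/2})$ with $0 \le \chi \le 1$, $\chi = 1$ on
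$B_{r/4}$ and $|d \chi| \le C/r$. Put $\chi_i = \chi \eta_i$. Then
$\chi_i \rightarrow \chi$ in $W^{1,2}$. If $r$ is small then Proposition
\ref{hessian} applies to $g_i$, with $\eps = Cr^2$, and gives
\begin{equation} \label{3.12}
\limsup_{i \rightarrow \infty} \int \chi_i^2
\big( |\nabla G_i|^2 + |\Hess u_i|^2 \big) \dvol_{g_i} \le C r^{n+2}.
\end{equation}
Now apply (\ref{3.2}) to $g_i$, with $\Phi_{11} = \chi_i^2$ and the other
entries of $\Phi$ equal to zero. We obtain
\begin{equation} \label{3.13}
- \int A_i \, d\chi_i \cdot \chi_i \, dG_i^{11} \; dx \le
\int \chi_i^2 \big( K G_i^{11} + |\Hess u_i^1|^2 \big) \dvol_{g_i}.
\end{equation}

The functions $G_i^{11}$ converge to $G^{11}$ in measure, and are uniformly
bounded where $\chi_i \neq 0$. Hence
$\chi_i G_i^{11} \rightarrow \chi G^{11}$ and
$G_i^{11} d\chi_i \rightarrow G^{11} d\chi$ in $L^2$. It follows that
\[
\chi_i \, dG_i^{11} = d(\chi_i G_i^{11}) - G_i^{11} d\chi_i
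\]
converges to $\chi \, dG^{11}$ as a distribution. By (\ref{3.12}), it
converges weakly in $L^2$. Also, $A_i \, d\chi_i \rightarrow A \, d\chi$
strongly in $L^2$. Thus the left-hand side of (\ref{3.13}) converges to
$- \int A \, d\chi \cdot \chi \, dG^{11} \, dx$. By (\ref{3.2}) for $g$, this
equals
\[
\int \chi^2 \big( \Ric_g(\nabla u^1, \nabla u^1) + |\Hess u^1|^2 \big)
\dvol_g .
\]
Using (\ref{3.12}) on the right-hand side of (\ref{3.13}), we conclude that
\[
\int \chi^2 \Ric_g(\nabla u^1, \nabla u^1) \, \dvol_g \le
K \int \chi^2 G^{11} \dvol_g + C r^{n+2}.
\]
Dividing by $\int \chi^2 \dvol_g$, which is at least $r^n/C$, and letting
$r \rightarrow 0$ gives $\Ric_g(e,e) \le K$.
\end{proof}

\section{H\"older metrics} \label{sect4}

With a H\"older bound, there is no set to cut out, and the estimate of
Subsection \ref{subsect3.1} leads to compactness. Subsection
\ref{subsect4.1} proves parts (a) and (b) of Theorem \ref{holder}.
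Subsection \ref{subsect4.2} proves part (c).

\subsection{Convergence of the Ricci measure} \label{subsect4.1}

Any sequence in $\cM(\alpha, \Lambda, K)$ has a subsequence that converges
uniformly to a $C^\alpha$-metric. So let $g_i \in \cM(\alpha, \Lambda, K)$
converge uniformly to $g$. Given $m \in M$, choose smooth coordinates $x$
centered at $m$ with $g(m) = \delta$. Define $u_i$ and $u$ on $B_r$ as in
Subsection \ref{subsect3.2}. We have
\[
\dive \big( A_i \nabla (u_i - x) \big) =
- \dive \big( (A_i - A_i(m)) \nabla x \big).
\]
By the Schauder estimates, $u_i$ is bounded in $C^{1,\alpha}(B_r)$ and
$|du_i - I| \le C r^\alpha$, with $C$ independent of $i$ and $r$. It follows
that $u_i \rightarrow u$ in $C^1$.

Fix $r$ so small that for large $i$, we have $|du_i - I| \le \frac{1}{10}$
and $|G_i - I| \le \eps_0$ on $B_r$. Then $u_i$ and $u$ are coordinate
systems on $B_r$. For large $i$, the image $u_i(B_{r/2})$ contains the ball
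$B'$ of radius $r/3$ around $u(m)$. On $B'$, put
$\gamma_i = G_i \circ u_i^{-1}$ and $\gamma = G \circ u^{-1}$. These are the
inverse matrices of $g_i$ and $g$ in their respective harmonic coordinates,
and $\gamma_i \rightarrow \gamma$ uniformly.

\begin{proposition} \label{strong}
We have $\gamma \in W^{1,2}(B')$, and $\gamma_i \rightarrow \gamma$ strongly
in $W^{1,2}_{loc}(B')$.
\end{proposition}
\begin{proof}
By Proposition \ref{hessian}, the sequence $\gamma_i$ is bounded in
$W^{1,2}(B')$. Hence it converges weakly to $\gamma$ there. Put
$\eps_i = \sup |\gamma_i - \gamma|$ and take $\chi \in C^\infty_c(B')$. Apply
(\ref{3.2}) to $g_i$, in the coordinates $u_i$, with
\[
\Phi = \chi^2 (\eps_i I + \gamma - \gamma_i).
\]
This matrix is nonnegative and of size $O(\eps_i)$. Using
$\Ric(g_i) \le K g_i$, (\ref{3.4}) and the $W^{1,2}$-bound, we obtain
\[
\int \chi^2 \big\langle \nabla (\gamma_i - \gamma)^{ab},
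\nabla \gamma_i^{ab} \big\rangle_{g_i} \dvol_{g_i} \le C \eps_i .
\]
If $\nabla \gamma_i^{ab}$ is replaced by $\nabla \gamma^{ab}$ then the
integral tends to zero, by weak convergence. Subtracting gives
$\int \chi^2 |\nabla (\gamma_i - \gamma)|^2 \rightarrow 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{holder}(a) and (b)]
Take $\chi \in C^\infty_c(B_r)$ with $\chi = 1$ on $B_{r/2}$. From
(\ref{3.2}) with $\Phi = \chi^2 I$, and Proposition \ref{hessian},
\[
\int \chi^2 \sum_a \big( K g_i - \Ric(g_i) \big)
(\nabla u_i^a, \nabla u_i^a) \, \dvol_{g_i} \le C .
\]
The tensor $K g_i - \Ric(g_i)$ is nonnegative and $|G_i - I| \le \eps_0$, so
this bounds $\int_{B_{r/2}} |\Ric(g_i)| \dvol_{g_i}$. Finitely many such balls
cover $M$. Thus every sequence in $\cM(\alpha, \Lambda, K)$ has a subsequence
along which $\int_M |\Ric| \dvol$ is bounded. This proves (a).

By Proposition \ref{strong}, the Christoffel symbols of $(u_i)_* g_i$
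converge in $L^2_{loc}(B')$ to those of $u_* g$. Hence the corresponding forms
(\ref{2.3}) converge, for each fixed $V$ and $W$. The symmetric products of
$V$ and $W$ span a dense subspace of the compactly supported continuous
sections of $S^2(TB') \otimes {\mathcal D}$. Together with (a), this shows
that $u_* g$ has a Ricci measure ${\mathcal R}$, and that ${\mathcal R}$ is
the weak-$*$ limit of $\Ric((u_i)_* g_i)$. In particular,
${\mathcal R} \le K u_* g$.

Finally, let $\omega$ be a continuous section of
$S^2(TM) \otimes {\mathcal D}$ with compact support in $u^{-1}(B')$. Since
$u_i \rightarrow u$ in $C^1$, the sections $(u_i)_* \omega$ converge uniformly
to $u_* \omega$. Using (a) again, $\int \langle \Ric(g_i), \omega \rangle$
converges to the value of ${\mathcal R}$ on $u_* \omega$. So the local
measures agree on overlaps, and a partition of unity completes the proof.
\end{proof}

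\begin{example} \label{torus}
Let $g$ be a smooth metric on $\R^n/\Z^n$ with $\Ric(g) \le 0$. We claim that
if $\| g - \delta \|_{C^\alpha}$ is small, in terms of $n$ and $\alpha$, then
$g$ is flat. Let $u^a$ be a harmonic function on $\R^n$ that differs from
$x^a$ by a periodic function. The Schauder estimates give
$|G - I| \le \eps_0$. The proof of Proposition \ref{hessian} only involves
the forms $du^a$, so it applies on the torus with $\chi = 1$ and $K = 0$. It
shows that the coframe $\{du^a\}$ is parallel.
\end{example}

\subsection{Isometry groups} \label{subsect4.2}

Bochner's theorem says that a closed manifold with negative Ricci curvature
has no nonzero Killing field. Lott gave a version for singular metrics
\cite[Section 3.4]{Lott}. We apply the same sign argument to approximate
Killing fields.

\begin{proposition} \label{displacement}
If $K < 0$ then there is some $d > 0$ so that for each
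$g \in \cM(\alpha, \Lambda, K)$, every isometry of $g$ other than the
identity moves some point by at least $d$.
\end{proposition}
\begin{proof}
If not, there are $g_i \in \cM(\alpha, \Lambda, K)$ and isometries $f_i$ of
$g_i$ whose maximal displacements $d_i$ are positive and tend to zero. We can
assume that $g_i$ converges uniformly. Choose finitely many of the coordinate
systems of Subsection \ref{subsect4.1}, say $u_{i,k} \rightarrow u_k$ with
balls $B'_k$, so that the preimages under $u_k$ of the concentric balls
$\frac12 B'_k$ cover $M$. Let $\{\phi_k\}$ be a smooth subordinate partition
of unity.

Let $X_{i,k}$ be the local vector field whose components in the coordinates
$u_{i,k}$ are
\[
d_i^{-1} \, (u_{i,k} \circ f_i - u_{i,k}).
\]
These components are $g_i$-harmonic and uniformly bounded. By the Schauder
estimates, their first derivatives are uniformly bounded on $B'_k$. The
$C^{1,\alpha}$-bound on $u_{i,k}$ shows that in any fixed smooth chart,
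\[
X_{i,k}(x) = d_i^{-1} (f_i(x) - x) + O(d_i^\alpha).
\]
Hence $X_{i,k} - X_{i,l} \rightarrow 0$ uniformly on overlaps. Put
$X_i = \sum_k \phi_k X_{i,k}$. At a point of maximal displacement, the length
of $X_{i,k}$ is bounded away from zero for some $k$ with $\phi_k \neq 0$
there. The derivative bound then gives
\begin{equation} \label{4.4}
\liminf_{i \rightarrow \infty} \int_M |X_i|^2 \dvol_{g_i} > 0 .
\end{equation}

Fix $k$, write $X = X_{i,k}$ and work in the coordinates $y = u_{i,k}$. The
map $f_i$ becomes $y \mapsto y + d_i X(y)$. As it is an isometry,
\[
\gamma_i(y + d_i X) = (I + d_i DX) \, \gamma_i(y) \, (I + d_i DX)^T .
\]
Therefore the Lie derivative of $g_i^{-1}$ along $X$ is
\begin{align*}
& X^c \partial_c \gamma_i - DX \, \gamma_i - \gamma_i \, DX^T \\
& \qquad = \int_0^1 X^c \big[ \partial_c \gamma_i(y) -
\partial_c \gamma_i (y + t d_i X) \big] dt + O(d_i).
\end{align*}
The maps $y \mapsto y + t d_i X(y)$ converge to the identity in $C^1$,
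uniformly in $t$. By Proposition \ref{strong}, $\partial \gamma_i$ converges
in $L^2_{loc}$. Approximating its limit by continuous functions, we see that
the Lie derivative tends to zero in $L^2_{loc}$.

Let $S_i$ be the symmetric part of $\nabla X_i$. We have
$\nabla X_i = \sum_k \phi_k \nabla X_{i,k} + \sum_k d\phi_k \otimes X_{i,k}$.
The second sum tends to zero uniformly, since $\sum_k d\phi_k = 0$. Hence
$S_i \rightarrow 0$ in $L^2$. As
$\tr(\nabla X_i \circ \nabla X_i) \le |S_i|^2$, equation (\ref{1.1}) gives
\[
K \int_M |X_i|^2 \dvol_{g_i} \ge - \int_M |S_i|^2 \dvol_{g_i}.
\]
Since $K < 0$, this contradicts (\ref{4.4}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{holder}(c)]
Any $g \in \cM(\alpha, \Lambda, K)$ has a $\frac{d}{5}$-dense subset $Y$
whose cardinality $N$ is bounded independently of $g$. Given an isometry $f$,
choose a map $\bar f : Y \rightarrow Y$ that is within distance
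$\frac{d}{5}$ of $f|_Y$. If $\bar f_1 = \bar f_2$ then $f_1^{-1} f_2$ moves
each point of $M$ by at most $\frac{4d}{5}$, so $f_1 = f_2$. Thus there are at
most $N^N$ isometries.
\end{proof}

\section{Approximation with negative Ricci curvature} \label{sect5}

This section proves Theorem \ref{main}(b). Subsection \ref{subsect5.1} gives
two deformations of the Euclidean metric that lower the Ricci curvature to
first order. One is singular at a point and the other is singular along a
sphere of codimension two. In Subsection \ref{subsect5.2} the first one is
combined with Proposition \ref{island}, to repair a metric on a thin set. In
Subsection \ref{subsect5.3} the second one is used to arrange that only a thin
set needs repair. Some remarks conclude the section.

\subsection{Two linear deformations} \label{subsect5.1}

Fix a smooth convex function $\theta$ on $[0, \infty)$ with $\theta = 0$ on
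$[0,1]$, $\theta' > 0$ on $(1, \infty)$ and $\theta'' = 0$ on $[2, \infty)$.
Given $\gamma, \tau > 0$, define functions of $r > 0$ by
\begin{equation} \label{5.1}
z = (\tau/r)^\gamma, \qquad \varphi = \theta(z), \qquad
w = \varphi'' + \frac{\varphi'}{r}.
\end{equation}
Then $r \varphi' = - \gamma z \theta'(z)$ and
$r^2 w = \gamma^2 (z \theta'(z) + z^2 \theta''(z))$. By convexity,
$\theta(z) \le z \theta'(z)$. Hence
\begin{equation} \label{5.2}
0 \le - \frac{\varphi'}{r} \le \frac{w}{\gamma}, \quad
0 \le \varphi'' \le \Big( 1 + \frac{1}{\gamma} \Big) w, \quad
\varphi \le \frac{r^2 w}{\gamma^2}, \quad r^2 w \le C z .
\end{equation}
Also, $w$ is positive for $r < \tau$ and vanishes for $r \ge \tau$. It has a
positive lower bound on $(0, \tau']$ for each $\tau' < \tau$.

From (\ref{2.5}), any smooth function $f$ on $\R^n$ satisfies
\begin{equation} \label{5.3}
- 2 \cL_\delta (f \delta) = (n-2) \Hess f + (\Delta f) \, \delta .
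\end{equation}

\begin{lemma} \label{point}
There are a smooth symmetric $2$-tensor field $b$ and a bounded function
$w \ge 0$ on $\R^n$, both supported in $\{|x| \le 5\}$, so that on
$\{|x| \ge \frac12\}$ we have
\[
\cL_\delta b \le - \tfrac14 w \delta, \qquad
|b| + |\partial b| + |\partial^2 b| \le C w .
\]
Furthermore, $w$ has a positive lower bound on $\{\frac12 \le |x| \le 4\}$.
\end{lemma}
\begin{proof}
Take $r = |x|$, $\tau = 5$ and $\gamma = 4n$ in (\ref{5.1}). Put
$b = \varphi(r) \delta$ for $r \ge \frac12$, and extend $b$ and $w$ smoothly
over the remaining ball. By (\ref{5.3}), the eigenvalues of
$- 2 \cL_\delta b$ are $(n-1) w$ in the radial direction, and
$w + (2n-4) \varphi'/r$ in the other directions. By (\ref{5.2}), they are at
least $w/2$. The other claims also follow from (\ref{5.2}).
\end{proof}

That proof needs $\gamma$ to be large. The point of the next lemma is that in
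codimension two, a nonconformal deformation allows $\gamma$ to be arbitrarily
small. Let $Z$ be the unit sphere in
$\R^{n-1} \times \{0\} \subset \R^n$, and let $r$ now denote the distance
from $Z$.

\begin{lemma} \label{string}
For each $\gamma > 0$, there are $\tau \in (0, \frac12)$, $C < \infty$, a
smooth symmetric $2$-tensor field $h$ on $\R^n - Z$ and a function $w \ge 0$
on $\R^n - Z$, with the following properties. Both $h$ and $w$ vanish for
$r \ge \tau$, we have $w \ge C^{-1}$ for $r \le \tau/2$, and
\begin{equation} \label{5.6}
\cL_\delta h \le - \tfrac13 w \delta, \qquad
|h| + r |\partial h| + r^2 |\partial^2 h| \le C r^2 w, \qquad
r^2 w \le C r^{-\gamma}.
\end{equation}
\end{lemma}
\begin{proof}
Write $x = (x', x^n)$. On $\{r < \frac12\}$, put
$P = (d|x'|)^2 + (dx^n)^2$. This is the orthogonal projection onto the
$2$-planes normal to $Z$, and it has bounded derivatives. With $\varphi$ and
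$w$ as in (\ref{5.1}), put
\[
h = \varphi(r) \, (\delta + B P), \qquad B = \frac{n-2}{\gamma}.
\]
We have $\Hess \varphi = H + O(|\varphi'|)$, where
\[
H = \varphi'' \, dr^2 + \frac{\varphi'}{r} \, (P - dr^2).
\]
Note that $HP = PH = H$ and $\tr H = w$. Also, $\tr P = 2$. From (\ref{2.5}),
\begin{align*}
2 \cL_\delta (\varphi P) & = HP + PH - wP - 2H + O(|\varphi'| + \varphi) \\
& = - wP + O(|\varphi'| + \varphi).
\end{align*}
Combining this with (\ref{5.3}) and (\ref{5.2}) gives
\[
- 2 \cL_\delta h = (n-2) H + B w P + w \delta + O(rw),
\]
where the implied constant depends on $n$ and $\gamma$, but not on $\tau$.
By (\ref{5.2}), $H \ge - \gamma^{-1} w P$, so $(n-2) H + B w P \ge 0$. Taking
$\tau$ small gives the first inequality in (\ref{5.6}). The other claims
follow from (\ref{5.2}).
\end{proof}

\subsection{Repairing a metric on a thin set} \label{subsect5.2}

The next statement is a quantitative form of Lohkamp's covering argument. In
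it, norms, distances and covariant derivatives refer to $g$.

\begin{proposition} \label{repair}
There are positive constants $c$, $C$ and $L$, depending only on $n$, so that
the following holds. Given a smooth metric $g$ on $M$ and $K \in \R$, let
$\rho > 0$ be sufficiently small in terms of $g$ and $K$. Let $g_1$ be a
smooth metric with
\begin{equation} \label{5.8}
|g_1 - g| + \rho \, |\nabla (g_1 - g)| + \rho^2 |\nabla^2 (g_1 - g)| \le c .
\end{equation}
Suppose that $\Ric(g_1) < K g_1$ outside of a closed set $E$. Then there is a
smooth metric $g_2$ with $\Ric(g_2) < K g_2$ everywhere, which equals $g_1$
outside of the $5\rho$-neighborhood of $E$ and satisfies
\[
L^{-1} g \le g_2 \le L g, \qquad |\nabla (g_2 - g_1)| \le C / \rho .
\]
\end{proposition}
\begin{proof}
Multiply all metrics by $\rho^{-2}$. This replaces $K$ by $K' = K \rho^2$,
which we can take to be as small as needed. Let $\{q_k\}$ be a maximal
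$3$-separated subset of $E$. If $\rho$ is small then in $g$-normal
coordinates on $B(q_k, 6)$, the metric $g_1$ is within $Cc$ of $\delta$ in
$C^2$. Use these coordinates to transfer $b$ and $w$ from Lemma \ref{point},
and $b^*$ from Proposition \ref{island}, to $M$. Call the results $b_k$,
$w_k$ and $b_k^*$. The balls $B(q_k, 6)$ have overlap bounded in terms of
$n$, and the closed balls $\overline B(q_k, 1)$ are disjoint. Put
\[
g' = g_1 + \eps \sum_k b_k, \qquad g_2 = g' + \sum_k b_k^* .
\]
We will choose $\eps$ small, then $c$ small compared with $\eps$, and then
$\rho$. The constants $c_1$, $C_1$ and $c_2$ below depend only on $n$.

Let $\Omega$ be the complement of $\bigcup_k B(q_k, \frac12)$. By Lemma
\ref{point} and (\ref{2.4}), on $\Omega$ we have
\begin{equation} \label{5.9}
\Ric(g') \le \Ric(g_1) - \frac{\eps}{5} \sum_k w_k \, g_1, \qquad
|g' - g_1| \le C \eps \sum_k w_k .
\end{equation}
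As $K'$ is small, it follows that $\Ric(g') < K' g'$ on $\Omega - E$. On
$\Omega \cap B(q_k, 4)$, the function $w_k$ has a positive lower bound and
$|\Ric(g_1)| \le Cc$. Since $c$ is small compared with $\eps$, we get
\begin{equation} \label{5.10}
\Ric(g') \le - c_1 \eps \, \delta \qquad \text{on } \Omega \cap B(q_k, 4).
\end{equation}
The balls $B(q_k, 4)$ cover $E$. Hence $\Ric(g') < K' g'$ on all of $\Omega$.

It remains to consider $g_2$ on a ball $B(q_k, 1)$. There $g' = \delta + a$
with $\|a\|_{C^2} \le C \eps$. For small $\eps$, the metrics
$\delta + t a + t' b^*$ with $t, t' \in [0,1]$ are uniformly positive
definite. Their Ricci tensors are smooth functions of their $2$-jets.
Integrating the mixed derivative in $t$ and $t'$ gives, pointwise,
\[
\Ric(g_2) \le \Ric(g') + \Ric(\delta + b^*) +
C_1 \eps \big( |b^*| + |\partial b^*| + |\partial^2 b^*| \big) \delta .
\]
The $2$-jet of $b^*$ vanishes on the unit sphere. Choose
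$r_1 \in (\frac12, 1)$, independent of $\eps$, so that the last term is at
most $\frac12 c_1 \eps \delta$ for $r_1 \le |x| \le 1$. On this annulus,
(\ref{5.10}) and $\Ric(\delta + b^*) \le 0$ give
$\Ric(g_2) \le - \frac12 c_1 \eps \delta$. On $\{|x| \le r_1\}$ we have
$\Ric(\delta + b^*) \le - c_2 \delta$, and so
$\Ric(g_2) \le - \frac12 c_2 \delta$ if $\eps$ is small. In both regions,
$\Ric(g_2) < K' g_2$ once $K'$ is small. The remaining claims are clear from
the definition of $g_2$, after scaling back.
\end{proof}

\subsection{Concentration in codimension two} \label{subsect5.3}

\begin{proof}[Proof of Theorem \ref{main}(b)]
As $sp < 2$, we have $p < \infty$ and can fix $\gamma$ with
\begin{equation} \label{5.11}
0 < \gamma < \frac{2}{p} - s .
\end{equation}
Let $\tau$, $h$ and $w$ be given by Lemma \ref{string}. For small
$\ell > 0$, put
\begin{equation} \label{5.12}
\eps = \ell^{3/2}, \qquad \rho = \ell^{1 + 1/\gamma},
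\qquad \text{so that} \quad \eps (\ell/\rho)^\gamma = \ell^{1/2}.
\end{equation}
In what follows, constants are independent of $\ell$.

Let $\{p_j\}$ be a maximal $\frac{\tau \ell}{4}$-separated subset of $(M,g)$.
It has at most $C \ell^{-n}$ elements. Fix $z_0 \in Z$ and identify each
$T_{p_j}M$ isometrically with $\R^n$. Define
$\psi_j : B_4(z_0) \rightarrow M$ by
$\psi_j(x) = \exp_{p_j}(\ell (x - z_0))$. The images have bounded overlap. As
$\ell \rightarrow 0$, the metrics $\ell^{-2} \psi_j^* g$ converge to $\delta$
in $C^2$, uniformly in $j$. On the image of $\psi_j$, put
\[
r_j = \ell \, r \circ \psi_j^{-1}, \qquad
h_j = \eps \ell^2 (\psi_j)_* h, \qquad
w_j = \eps \ell^{-2} \, w \circ \psi_j^{-1},
\]
and extend $h_j$ and $w_j$ by zero. For small $\ell$, (\ref{5.6}) gives
\begin{equation} \label{5.13}
\begin{gathered}
\cL_g h_j \le - \tfrac14 w_j g, \qquad
r_j^2 w_j \le C \eps (\ell/r_j)^\gamma, \\
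|h_j| + r_j |\nabla h_j| + r_j^2 |\nabla^2 h_j| \le C r_j^2 w_j .
\end{gathered}
\end{equation}
Each point of $M$ has $r_j \le \tau \ell/4$ for some $j$. Hence
$\sum_j w_j \ge C^{-1} \ell^{-1/2}$ wherever the sum is defined. Also, for
$0 < \sigma \le \ell$,
\begin{equation} \label{5.14}
\vol \Big( \bigcup_j \{ r_j \le \sigma \} \Big) \le
C \ell^{-n} \, \ell^{n-2} \sigma^2 = C (\sigma/\ell)^2 .
\end{equation}

Let $\zeta$ be a smooth function that vanishes on $[0, \frac12]$ and is one
on $[1, \infty)$. Put
\[
g_1 = g + \sum_j \zeta(r_j/\rho) \, h_j, \qquad
E = \bigcup_j \{ r_j \le \rho \}.
\]
By (\ref{5.12}) and (\ref{5.13}), the left-hand side of (\ref{5.8}) is at most
$C \ell^{1/2}$. Outside of $E$, the cutoffs equal one and
$r_j^2 w_j \le C \ell^{1/2}$. So there, the error term in (\ref{2.4}) for
$\sum_j h_j$ is at most $C \ell^{1/2} \sum_j w_j$. Hence for small $\ell$,
\[
\Ric(g_1) \le \Ric(g) - \frac15 \sum_j w_j \, g < K g_1
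\qquad \text{on } M - E .
\]
Proposition \ref{repair} now gives a smooth metric $g_2$ with
$\Ric(g_2) < K g_2$ and $L^{-1} g \le g_2 \le L g$.

We must show that $g_2 \rightarrow g$ in $W^{s,p}$ as $\ell \rightarrow 0$.
Apply a dyadic partition of unity in $r_j$ to the $j$th summand of
$g_1 - g$. This writes $g_1 - g = \sum_\sigma f_\sigma$, where $\sigma$ runs
over the powers of two in $[\rho/4, \ell]$. By (\ref{5.13}) and (\ref{5.14}),
\[
|f_\sigma| + \sigma |\nabla f_\sigma| \le C \eps (\ell/\sigma)^\gamma,
\qquad \vol(\supp f_\sigma) \le C (\sigma/\ell)^2 .
\]
Using (\ref{2.2}) and (\ref{5.11}),
\[
\| g_1 - g \|_{W^{s,p}} \le
C \eps \ell^{-s} \sum_\sigma (\sigma/\ell)^{\frac2p - s - \gamma} \le
C \ell^{\frac32 - s}.
\]
Next, $g_2 - g_1$ is bounded, has derivative at most $C/\rho$, and is
supported in $\bigcup_j \{ r_j \le 7 \rho \}$. From (\ref{2.2}) and
(\ref{5.14}),
\[
\| g_2 - g_1 \|_{W^{s,p}} \le C \rho^{-s} (\rho/\ell)^{2/p} =
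C \, \ell^{\, \frac{1}{\gamma} \left( \frac2p - s \right) - s}.
\]
By (\ref{5.11}), the last exponent is greater than $1 - s \ge 0$. Thus both
norms tend to zero with $\ell$.
\end{proof}

\subsection{Remarks} \label{subsect5.4}

\begin{remark} \label{border}
Suppose that $sp = 2$. If $(s,p) = (1,2)$ and a uniformly elliptic sequence
converges strongly in $W^{1,2}$, then its Christoffel symbols converge in
$L^2$. An upper Ricci bound then passes to the limit, by the continuity of
(\ref{2.3}). We do not know whether boundedness in $W^{1,2}$ is enough, nor
what happens when $sp = 2$ and $p > 2$.
\end{remark}

\begin{remark}
The proof of Theorem \ref{main}(a) is local. It applies on a noncompact
manifold, with bounds on compact subsets. It also shows that a compactly
supported deformation can only produce new negative Ricci curvature, in a
limit, if it is irregular on a set of nonnegligible capacity. More precisely,
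the Sobolev bound was only used to obtain the functions $\eta_i$ of
Proposition \ref{cutoff}. For the sequences in Theorem \ref{main}(b), such
functions cannot exist on all small balls around a point where
$\Ric(g) \le Kg$ fails.
\end{remark}

\end{document}
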